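\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\paragraph}[1]{\par\medskip\noindent\textbf{#1}\hspace{1ex}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\grad}{\nabla}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Absolute Continuity on Periodic Surfaces]{Absolute Continuity of the Spectrum on Periodic Planar Domains and on Homology Covers of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $\Omega$ be a singly or doubly periodic planar Lipschitz domain, possibly with holes.
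  We prove that every periodic operator $-\dv(A\grad)+V$ on $\Omega$, with real, bounded, measurable, uniformly elliptic coefficients and mixed Dirichlet and Neumann boundary conditions, has purely absolutely continuous spectrum.
  The same holds on the maximal abelian cover of any compact oriented surface with non-zero first Betti number.
  The main step shows that the nodal domains of a rapidly growing real Bloch wave are thin, and wind around the surface.
\end{abstract}
\maketitle

\section{Introduction.}

Let $M$ be a compact surface, possibly with boundary, and lift a self-adjoint second order elliptic operator from $M$ to an infinite abelian cover.
This paper is concerned with two questions.
\begin{enumerate}
  \item
    Is the spectrum of the lifted operator purely absolutely continuous, even if the cover has holes or handles and the coefficients are discontinuous?
  \item
    What do the nodal domains of a real Bloch wave look like when its rate of exponential growth is large?
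\end{enumerate}
Theorem~\ref{t:ac} answers the first question for all periodic planar Lipschitz domains and for maximal abelian covers.
It is deduced from Theorem~\ref{t:nodal}, which addresses the second.
We begin by describing the earlier work.

\subsection{Absolute Continuity for Periodic Operators in the Plane.}

The spectrum of a periodic elliptic operator is a union of bands, and it is absolutely continuous unless one of them collapses to a point.
Thomas~\cite{Thomas73} excluded such \emph{flat bands} for $-\Delta+V$ by finding complex quasi-momenta at which the operator is invertible.
It is a long standing conjecture that they are also absent when the leading coefficients vary and are sufficiently regular (see~\cite[Conjecture 6.13]{Kuchment16}).
This is known under a reflection symmetry~\cite{Friedlander02}, and a recent preprint proves it for generic coefficients~\cite{Generic26}.
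For measurable coefficients, Armstrong, Kuusi and Smart~\cite{ArmstrongKuusiSmart23} excluded eigenvalues near the bottom of the spectrum.
In dimension three and higher one cannot hope for the full statement without regularity, because Filonov~\cite{Filonov01} constructed H\"older continuous coefficients with a flat band.

Much more is known in dimension two.
Morame~\cite{Morame98} treated smooth metrics on the plane (see also~\cite{BirmanSuslina00,KuchmentLevendorskii02}), and simply connected waveguides were treated in~\cite{SobolevWalthoe02,ShterenbergSuslina03}.
The result closest to ours is due to Shargorodsky and Sobolev~\cite{ShargorodskySobolev03}.
They allow rough simply connected waveguides and a measurable matrix $A$, provided that $\det A$ has some regularity.
These proofs pass to isothermal coordinates, and then follow Thomas on the plane or on a straight strip.
Two basic cases cannot be reduced in this way.
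\begin{enumerate}
  \item
    \emph{Domains with holes.}
    An example is the Dirichlet or Neumann Laplacian outside a periodic array of obstacles.
    No change of variables turns this domain into a plane or a strip.
  \item
    \emph{Discontinuous media.}
    An example is $-\dv(\varepsilon^{-1}\grad)$ with a piecewise constant function $\varepsilon$, which governs two dimensional photonic crystals~\cite{Kuchment01}.
    Isothermal coordinates do not remove the jumps of $\det A$.
\end{enumerate}
To the best of our knowledge, absolute continuity has remained open in both cases in the absence of further assumptions.
Corollary~\ref{c:planar} settles them together.
It requires no symmetry, genericity or continuity of the coefficients, and it holds at all energies.

The question makes sense on any abelian cover.
Kobayashi, Ono and Sunada~\cite{KobayashiOnoSunada89} showed that eigenvalues do occur on some abelian covers of closed manifolds.
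They also occur on maximal abelian covers of graphs, where they were classified by Li, Magee, Sabri and Thomas~\cite{LiMageeEA25}.
Corollary~\ref{c:homology} shows that they never occur on the maximal abelian cover of an oriented surface, provided this cover is infinite.

\subsection{Twisted Operators and Nodal Domains.}

Our setting is that of Geng and Iyer~\cite{GengIyer18}, who studied heat kernels on abelian covers with mixed boundary conditions.
Following~\cite{Lott92,KotaniSunada00}, they replace the cover by a family of twisted operators on the base.
They then divide by a positive eigenfunction, and find that the principal eigenvalue detects whether or not the twist is trivial.

A flat band is not a principal eigenvalue, so this does not apply directly.
However, a flat band persists for all complex twists, and in particular for large \emph{real} ones.
The corresponding Bloch wave is real, and it is a positive eigenfunction on each of its nodal domains.
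Dividing by a positive solution, we show that these domains are thin when the twist is large.
A thin domain has a large untwisted principal eigenvalue, and so the twist has to be non-trivial on every nodal domain.
Since positive and negative nodal domains cannot cross, this leads to a topological contradiction.

The positive solution that we divide by is built on the complement of the nodal set.
This device, followed by a quasiconformal change of variables, is due to Logunov, Malinnikova, Nadirashvili and Nazarov~\cite{LogunovEA20}, who used it for the Landis conjecture.
Related reductions appear in~\cite{Alessandrini12,KenigSilvestreWang15}.
What we add is a maximum principle for the limiting growth rate of Bloch waves, and the topological argument.

\subsection{Cases that Remain Open.}

Our proof needs real coefficients and dimension two.
It says nothing about magnetic fields, which several of the papers above do allow, or about the conjecture in higher dimensions.
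We also do not treat every abelian cover of a surface.
For instance, $\Z$-covers of closed surfaces do not satisfy the hypotheses of Theorem~\ref{t:ac}.

\paragraph{Plan of this paper.}
Section~\ref{s:ac} contains the statement on absolute continuity, and Section~\ref{s:nodal} the statement on nodal domains.
In Section~\ref{s:acProof} we deduce the first from the second, and in Section~\ref{s:nodalProof} we prove the second.

\section{Absolute Continuity on Abelian Covers of Surfaces.}\label{s:ac}

Let $M$ be the closure of a connected Lipschitz domain in a closed oriented Riemannian surface.
The boundary of $M$ may be empty.
We write $\partial M=\partial_D M\cup\partial_N M$, where each piece is a finite union of boundary circles and closed arcs, and the two pieces meet only at end points of arcs.

Let $A$ be a measurable field of symmetric endomorphisms of the tangent bundle, and let $V$ and $w$ be real measurable functions on $M$.
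We assume that
\begin{equation}\label{e:bounds}
  \Lambda^{-1}\le A\le\Lambda\,,\qquad
  \Lambda^{-1}\le w\le\Lambda\,,\qquad
  |V|\le\Lambda\,,
\end{equation}
for some constant $\Lambda$.
Let $\hat M$ be a connected normal cover of $M$ with deck transformation group $G\cong\Z^d$, $d\ge1$, and lift all of this data to $\hat M$.
The quadratic form
\begin{equation*}
  \int_{\hat M} A\grad u\cdot\grad\bar u+V|u|^2\,,
  \qquad u\in W^{1,2}(\hat M)\,,\quad u=0\text{ on }\partial_D\hat M\,,
\end{equation*}
defines a self-adjoint operator $\mathcal L$ on $L^2(\hat M,w\,dx)$.
It acts as $w^{-1}(-\dv(A\grad)+V)$, with Dirichlet conditions on $\partial_D\hat M$ and conormal Neumann conditions on $\partial_N\hat M$.

Let $E_G\subseteq H^1(M;\R)$ be the space of classes that vanish on every loop whose lifts to $\hat M$ are closed.
Thus $E_G\cong\hom(G,\R)$.

\begin{theorem}\label{t:ac}
  Suppose that one of the following conditions holds.
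  \begin{enumerate}
    \item[(A)]
      The genus of $M$ is at least one, and $E_G$ contains every class that vanishes on all the boundary circles of $M$.
    \item[(B)]
      There is a topological embedding of $M$ in $\C\setminus\{0\}$ for which the winding number around $0$ is a non-zero element of $E_G$.
  \end{enumerate}
  Then the spectrum of $\mathcal L$ is purely absolutely continuous.
\end{theorem}

The two cases of main interest are the following.

\begin{corollary}[Periodic planar domains]\label{c:planar}
  Let $G$ be a discrete group of translations of $\R^2$ of rank one or two.
  Let $\Omega\subseteq\R^2$ be a connected $G$-invariant Lipschitz domain such that $\bar\Omega/G$ is compact.
  For any $G$-periodic coefficients and boundary conditions as above, the operator $w^{-1}(-\dv(A\grad)+V)$ on $\Omega$ has purely absolutely continuous spectrum.
\end{corollary}

\begin{proof}
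  Put $M=\bar\Omega/G$.
  Since $\Omega$ is connected, the map $H_1(M;\Z)\to G$ is onto.
  If $G$ has rank one, then $M$ lies in the cylinder $\R^2/G\cong\C\setminus\{0\}$, and (B) holds.
  If $G$ has rank two, then $M$ lies in a torus, and the intersection form of $M$ is the pull back of that of the torus.
  Hence $M$ has genus one, and the kernel of $H_1(M;\Z)\to G$ is the radical of this form.
  The radical is spanned by the boundary circles, so (A) holds.
\end{proof}

\begin{corollary}[Homology covers]\label{c:homology}
  If $H_1(M;\Z)\ne0$ and $\hat M$ is the maximal abelian cover of $M$, then $\mathcal L$ has purely absolutely continuous spectrum.
\end{corollary}

\begin{proof}
  Here $E_G=H^1(M;\R)$, so (A) holds if the genus is positive.
  Otherwise $M$ is a sphere with at least two holes, and we obtain (B) by placing $0$ and $\infty$ in different holes.
\end{proof}

\begin{remark}[Photonic crystals]
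  For waves that travel in the plane of periodicity of a two dimensional medium, Maxwell's equations split into the scalar operators $-\mu^{-1}\dv(\varepsilon^{-1}\grad)$ and $-\varepsilon^{-1}\dv(\mu^{-1}\grad)$.
  Perfectly conducting rods impose Neumann conditions on the first and Dirichlet conditions on the second.
  Corollary~\ref{c:planar} applies to both, for all measurable $\varepsilon$ and $\mu$ that are bounded between positive constants.
\end{remark}

\section{The Nodal Domains of Real Bloch Waves.}\label{s:nodal}

Let $\tilde M$ be the maximal abelian cover of $M$, whose deck transformation group is $H_1(M;\Z)$.
Fix a Euclidean norm on $H^1(M;\R)$.
Given an energy $\lambda\in\R$, we write $Q=V-\lambda w$ and consider the equation
\begin{equation}\label{e:main}
  -\dv(A\grad u)+Qu=0
\end{equation}
on $\tilde M$, with the above boundary conditions.
Solutions are always understood in the weak sense.
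They belong to $W^{1,2}$ of every compact part of $\tilde M$, and they are continuous up to the boundary (see Section~\ref{s:reflect}).

\begin{definition}
  Let $\chi\colon H_1(M;\Z)\to\C\setminus\{0\}$ be a homomorphism.
  A \emph{Bloch wave} with multiplier $\chi$ is a non-zero solution of~\eqref{e:main} such that
  \begin{equation*}
    u(gx)=\chi(g)\,u(x)\qquad\text{for all } g\in H_1(M;\Z)\,,\ x\in\tilde M\,.
  \end{equation*}
  Its \emph{exponent} is the class $\tau=\log|\chi|\in H^1(M;\R)$.
  The Bloch wave is \emph{real} if $u$ and $\chi$ are real valued.
\end{definition}

The zero set of a Bloch wave is invariant under deck transformations, so we regard it as a subset of $M$.
The connected components of its complement in $M$ are the \emph{nodal domains}.
The next result places no restriction on the topology of $M$.

\begin{theorem}\label{t:nodal}
  For every $\lambda\in\R$ and $\delta>0$ there exists $R>0$ such that each real Bloch wave with energy $\lambda$ and exponent $|\tau|\ge R$ has the following properties.
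  \begin{enumerate}
    \item
      It has a zero in every ball of radius $\delta$ contained in the interior of $M$.
    \item
      Each of its nodal domains contains a loop $\gamma$ with $\tau(\gamma)\ne0$.
  \end{enumerate}
\end{theorem}

\begin{remark}[The flat torus]
  For $-\Delta$ on $\R^2/\Z^2$, the functions $e^{\tau\cdot x}\cos(m\cdot x)$ are real Bloch waves whenever $m\in2\pi\Z^2$, $m\cdot\tau=0$ and $|m|^2=|\tau|^2+\lambda$.
  Their nodal domains are strips of width $\pi/|m|$ that run parallel to $\tau$.
  Theorem~\ref{t:nodal} is a qualitative version of this picture.
  Our proof uses compactness, and gives no estimate for $R$.
\end{remark}

\section{Proof of Theorem~\ref{t:ac}.}\label{s:acProof}

A flat band produces a Bloch wave for every multiplier in a complex torus.
We will show that the real members of this family cannot all obey Theorem~\ref{t:nodal}.

\paragraph{Plan of this section.}
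Section~\ref{s:twisted} recalls the decomposition into twisted operators.
Section~\ref{s:acMain} proves Theorem~\ref{t:ac}, assuming Theorem~\ref{t:nodal} and a lemma on continuous families of Bloch waves (Lemma~\ref{l:select}).
That lemma is proved in Section~\ref{s:select}.

\subsection{The Twisted Operators.}\label{s:twisted}

Choose a compactly supported Lipschitz function $\eta$ on $\tilde M$ whose translates sum to $1$, and define
\begin{equation*}
  X(x)=\sum_{g\in H_1(M;\Z)}\eta(g^{-1}x)\,g\ \in H_1(M;\R)\,.
\end{equation*}
Then $X(gx)=X(x)+g$.
For $\omega\in H^1(M;\C)$, the gradient of the function $\omega(X)$ descends to a bounded vector field $b_\omega$ on $M$, which is linear in $\omega$.

Let $\mathcal W$ be the space of functions in $W^{1,2}(M)$ that vanish on $\partial_DM$.
The Bloch waves with multiplier $e^\omega$ are the functions $u=e^{\omega(X)}p$, where $p\in\mathcal W$ is non-zero and
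\begin{equation}\label{e:twisted}
  \int_M A(\grad p+p\,b_\omega)\cdot(\grad\psi-\psi\,b_\omega)+Qp\psi=0
  \qquad\text{for all }\psi\in\mathcal W\,.
\end{equation}
Give $\mathcal W$ the inner product $\int A\grad p\cdot\grad\bar\psi+p\bar\psi$.
By Rellich's theorem, \eqref{e:twisted} takes the form
\begin{equation}\label{e:fredholm}
  p+K(\omega)p=0\,,
\end{equation}
where $K(\omega)$ is a compact operator on $\mathcal W$.
It is a polynomial in $\omega$, and it is real when $\omega$ is real.

\begin{lemma}[Flat bands]\label{l:flat}
  If the spectrum of $\mathcal L$ is not purely absolutely continuous, then for some $\lambda\in\R$ there is a Bloch wave with energy $\lambda$ and multiplier $e^\omega$ for every $\omega\in E_G\otimes\C$.
\end{lemma}

\begin{proof}
  This is standard (see~\cite{Thomas73,Kuchment16}), and we only recall the steps.
  The Fourier transform in $G$ identifies $\mathcal L$ with a direct integral of operators $\mathcal L(k)$ on $L^2(M,w\,dx)$, where $k$ runs over a fundamental domain of the lattice $2\pi\hom(G,\Z)$ in $E_G$.
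  The eigenvalue equation $\mathcal L(k)p=\lambda p$ is~\eqref{e:twisted} with $\omega=ik$.
  These operators are self-adjoint, and their resolvents are compact and real analytic in $k$.
  A direct integral of such a family has no singular continuous spectrum~\cite{FilonovSobolev06}.

  Therefore $\mathcal L$ has an eigenvalue $\lambda$.
  By~\cite[Theorem XIII.85]{ReedSimon78}, $\lambda$ is an eigenvalue of $\mathcal L(k)$ for a set of $k$ of positive measure.
  The set of $\omega\in E_G\otimes\C$ for which~\eqref{e:fredholm} has a non-zero solution is locally the zero set of a holomorphic function.
  It meets $iE_G$ in a set of positive measure, and so it is the whole space.
\end{proof}

\subsection{Proof of Absolute Continuity (Theorem~\ref{t:ac}).}\label{s:acMain}

Suppose that the conclusion of Theorem~\ref{t:ac} fails, and fix $\lambda$ as in Lemma~\ref{l:flat}.
Apply Theorem~\ref{t:nodal} with $\delta$ so small that the interior of $M$ contains a ball of radius $\delta$, and let $R$ be the resulting constant.
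Under condition (B) a single Bloch wave is enough.

\begin{proof}[Proof of Theorem~\ref{t:ac} under condition (B)]
  Let $\omega_0\in E_G$ be the winding number, and choose $t$ with $t|\omega_0|\ge R$.
  Lemma~\ref{l:flat}, applied to $\omega=(t+i\pi)\omega_0$, gives a Bloch wave with the real multiplier
  \begin{equation*}
    \chi(g)=(-e^t)^{\omega_0(g)}\,.
  \end{equation*}
  Taking its real or imaginary part, we may assume that it is real.
  By Theorem~\ref{t:nodal}, some nodal domain contains a loop with non-zero winding number.
  We push this loop slightly into the interior of $M$, and replace it by a nearby closed polygon in $\C$.
  The polygon contains a simple closed polygon $\gamma$ with non-zero winding number, and this number must be $\pm1$.
  Hence $\chi(\gamma)<0$, so $u$ changes sign along a lift of $\gamma$.
  This is impossible, because $\gamma$ lies in a nodal domain.
\end{proof}

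Under condition (A) we let the exponent vary over a sphere.
The space of Bloch waves may jump in dimension along the way, and the next lemma deals with this.

\begin{lemma}[A continuous family of Bloch waves]\label{l:select}
  Let $E\subseteq H^1(M;\R)$ be a subspace of dimension $\ell+1\ge2$, and let $\Sigma$ be the sphere of radius $R$ in $E$.
  Suppose that $e^\tau$ is the multiplier of a Bloch wave with energy $\lambda$ for each $\tau\in\Sigma$.
  Then there exist a closed $\ell$-dimensional manifold $Y$, a smooth map $y\mapsto\tau_y$ from $Y$ to $\Sigma$ of degree $1$ modulo $2$, and real Bloch waves $e^{\tau_y(X)}p_y$, with the following property.
  The function $p_y$ is defined up to sign, and locally on $Y$ the sign can be chosen so that $y\mapsto p_y$ is continuous with values in $C(M)$.
\end{lemma}

We postpone the proof of Lemma~\ref{l:select}, and first use it to finish the argument.

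\begin{proof}[Proof of Theorem~\ref{t:ac} under condition (A)]
  Let $\bar M$ be the closed surface obtained by attaching a disc to each boundary circle of $M$, and put $\mathcal E=H_1(\bar M;\R)$.
  The intersection form on $\mathcal E$ is non-degenerate.
  The dual of $\mathcal E$ is the space $E$ of classes in $H^1(M;\R)$ that vanish on the boundary circles.
  By assumption $E\subseteq E_G$ and $\dim E\ge2$, so Lemma~\ref{l:select} applies.
  We call a subspace of $\mathcal E$ \emph{rational} if it is spanned by integral classes.
  Fix $\xi\in\mathcal E$ that lies in no proper rational subspace.
  We will construct a continuous map $c\colon Y\to\mathcal E$ such that
  \begin{equation}\label{e:goal}
    \tau_y(c(y))>0\qquad\text{and}\qquad c(y)\notin(0,\infty)\,\xi\qquad\text{for all }y\in Y\,.
  \end{equation}
  This gives a contradiction.
  Indeed, identify $\mathcal E$ with $E$ by means of the inner product.
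  The first condition shows that $Rc/|c|$ is homotopic to $y\mapsto\tau_y$ as a map into $\Sigma$, so it has odd degree.
  The second shows that it is not onto.

  Let $\tilde Y$ be the double cover of $Y$ that consists of the pairs $(y,p)$ with $p=\pm p_y$.
  For such a pair, let $U^+$ and $U^-$ be the subspaces of $\mathcal E$ spanned by the loops in $\{p>0\}$ and in $\{p<0\}$ respectively.
  These subspaces are rational.
  By Theorem~\ref{t:nodal}, $p$ vanishes at an interior point of $M$, so by Harnack's inequality it takes both signs.
  Theorem~\ref{t:nodal} then shows that each of the two sets contains a loop $\gamma$ with $\tau_y(\gamma)>0$.
  Disjoint loops have intersection number zero, and so $U^+$ and $U^-$ are orthogonal for the intersection form.
  Consequently
  \begin{equation}\label{e:dims}
    0\ne U^\pm\ne\mathcal E\qquad\text{and}\qquad\dim U^++\dim U^-\le\dim\mathcal E\,.
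  \end{equation}

  If $p>0$ on a loop $\gamma$ and $\tau_y(\gamma)>0$, then the same is true at all nearby points of $\tilde Y$.
  A partition of unity therefore gives a continuous map $c^+\colon\tilde Y\to\mathcal E$ with $c^+\in U^+$ and $\tau_y(c^+)>0$.
  Put $c^-(y,p)=c^+(y,-p)$, which belongs to $U^-$.
  The unordered pairs $\{U^+,U^-\}$ and $\{c^+,c^-\}$ depend only on $y$.
  The sum $c^++c^-$ satisfies the first condition in~\eqref{e:goal}, and we modify it to obtain the second.

  Let $Y_0$ be the set of $y$ for which $U^++U^-=\mathcal E$.
  The spaces $U^\pm$ can only grow under a small perturbation of $(y,p)$.
  By~\eqref{e:dims}, it follows that $Y_0$ is open, and that $U^+$ and $U^-$ are distinct and locally constant over $Y_0$.
  Fix an enumeration of the rational subspaces of $\mathcal E$.
  For $y\in Y_0$, let $c'(y)$ be the one of $c^\pm$ whose space $U^\pm$ comes first, and let $c''(y)$ be the other.
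  Then $c'$ and $c''$ are continuous on $Y_0$.
  Now define
  \begin{equation*}
    Y_1=\bigl\{y\in Y : \xi=\alpha c^++\alpha'c^-\text{ for some }\alpha,\alpha'\ge0\bigr\}\,.
  \end{equation*}
  Since $\tau_y(c^\pm)$ is bounded below by a positive constant, the coefficients $\alpha,\alpha'$ are bounded, and so $Y_1$ is compact.
  Since $U^++U^-$ is rational, the choice of $\xi$ gives $Y_1\subseteq Y_0$.
  Choose a continuous function $\beta\colon Y\to[0,1]$ that vanishes on $Y_1$ and equals $1$ outside a compact subset of $Y_0$.
  Put
  \begin{equation*}
    c=c'+\beta c''\quad\text{on }Y_0\,,\qquad c=c^++c^-\quad\text{on }Y\setminus Y_0\,.
  \end{equation*}
  This map is continuous, and $\tau_y(c)>0$.
  Outside $Y_1$, it is not a positive multiple of $\xi$ by the definition of $Y_1$.
  On $Y_1$ we have $c=c'$, which lies in a proper rational subspace by~\eqref{e:dims}.
  This proves~\eqref{e:goal}.
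\end{proof}

\subsection{A Continuous Family of Bloch Waves (Proof of Lemma~\ref{l:select}).}\label{s:select}

We use Hironaka's principalization theorem in the following form~\cite{Hironaka64,BierstoneMilman97}.
Let $s_1,\dots,s_N$ be real analytic functions, not all zero, on a compact connected real analytic manifold $\Sigma$.
Then there are a compact real analytic manifold $Y$ and a map $\pi\colon Y\to\Sigma$, which is a finite composition of blow-ups with smooth nowhere dense centres, such that the ideal generated by the functions $s_j\circ\pi$ is locally principal.
The map $\pi$ is a diffeomorphism over a dense open set, so its degree is $1$ modulo $2$.

\begin{proof}[Proof of Lemma~\ref{l:select}]
  We work with real valued functions in $\mathcal W$.
  Choose an orthogonal projection $P$ of finite rank $N$ with $\|K(\tau)(I-P)\|\le1/2$ for all $\tau\in\Sigma$.
  For $v$ in the range of $P$, put
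  \begin{equation*}
    J(\tau)v=-\bigl(I+K(\tau)(I-P)\bigr)^{-1}K(\tau)v
    \qquad\text{and}\qquad
    B(\tau)v=v-PJ(\tau)v\,.
  \end{equation*}
  Equation~\eqref{e:fredholm} is equivalent to $p=J(\tau)Pp$.
  Hence $J(\tau)$ maps the kernel of $B(\tau)$ isomorphically onto the space of its solutions.
  Thus $B(\tau)$ is a real analytic $N\times N$ matrix that is singular for every $\tau\in\Sigma$.

  Let $r<N$ be the largest rank of $B(\tau)$.
  Choose an $r\times r$ minor that does not vanish identically, and adjoin one more column to it.
  The signed maximal minors of the resulting $r\times(r+1)$ matrix, padded with zeros, give a real analytic map $s\colon\Sigma\to\R^N$ with $s\not\equiv0$ and $Bs=0$.
  (If $r=0$, take $s$ to be a non-zero constant.)

  Apply the principalization theorem to the components of $s$, and put $\tau_y=\pi(y)$.
  Locally on $Y$ we have $s\circ\pi=\sigma\tilde s$, where $\sigma\not\equiv0$ is a scalar function and $\tilde s$ is analytic and nowhere zero.
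  On a dense set, $\tilde s$ spans the same line as $s\circ\pi$.
  By continuity, the line $\R\tilde s(y)$ is globally well defined and lies in the kernel of $B(\tau_y)$.
  Let $\pm p_y$ be the unit vectors of $\mathcal W$ in the line $\R J(\tau_y)\tilde s(y)$.
  With a local choice of sign, $p_y$ is continuous with values in $\mathcal W$.
  These functions are uniformly H\"older continuous on $M$ by Section~\ref{s:reflect}, so $p_y$ is also continuous with values in $C(M)$.
\end{proof}

\section{Proof of Theorem~\ref{t:nodal}.}\label{s:nodalProof}

Throughout this section $\lambda$ is fixed.
Constants depend on $M$, on the splitting of its boundary, and on $\Lambda$ and $\lambda$, but never on the Bloch wave.

\paragraph{Plan of this section.}
In Section~\ref{s:reflect} we remove the boundary by reflection, and list the local facts that we need.
In Section~\ref{s:nodalMain} we prove Theorem~\ref{t:nodal}, assuming Lemmas~\ref{l:poincare} and~\ref{l:divide}.
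These are proved in Sections~\ref{s:poincare} and~\ref{s:divide}.

\subsection{Removing the Boundary.}\label{s:reflect}

Take four copies of $M$, indexed by $(\epsilon_1,\epsilon_2)\in\{\pm1\}^2$.
Glue the copies that differ only in $\epsilon_1$ along $\partial_DM$, and those that differ only in $\epsilon_2$ along $\partial_NM$.
If $\partial_DM$ is empty we keep only $\epsilon_1=1$, and if $\partial_NM$ is empty we keep only $\epsilon_2=1$.
The result is a closed connected surface $S$ with a folding map $S\to M$.
We give $S$ the path metric, and compute gradients and integrals on each copy separately.

Every boundary point of $M$ has a bi-Lipschitz chart onto a half disc.
At a point of $\partial_DM\cap\partial_NM$ we compose this chart with the bi-Lipschitz map $re^{i\theta}\mapsto re^{i\theta/2}$, so that the two boundary pieces become the straight sides of a quarter disc.
Reflecting these charts, we obtain a finite atlas of bi-Lipschitz charts from $S$ onto the unit disc $\D$.
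A \emph{coordinate disc} is a round disc in one of these charts.

The same construction applied to $\tilde M$ gives a connected cover $\tilde S$ of $S$, with deck transformation group $H_1(M;\Z)$.
We extend $A$, $Q$ and $X$ evenly, and extend a solution of~\eqref{e:main} by $u(x,\epsilon_1,\epsilon_2)=\epsilon_1u(x)$.
If $\zeta$ is a Lipschitz test function on $\tilde S$, then $\sum_\epsilon\epsilon_1\zeta(\cdot,\epsilon_1,\epsilon_2)$ vanishes on $\partial_D\tilde M$.
Hence the extension solves~\eqref{e:main} on all of $\tilde S$.
A chart with differential $D$ replaces $A$ by $DAD^T/|\det D|$, and $Q$ by $Q/|\det D|$.
This preserves symmetry, uniform ellipticity, boundedness, and the value of $\det A$.
The following facts are therefore available in coordinate discs.

\begin{enumerate}
  \item[(L1)]
    Solutions are locally H\"older continuous, with bounds in terms of their $L^2$ norms, and non-negative solutions satisfy Harnack's inequality~\cite[Theorems 8.24 and 8.20]{GilbargTrudinger01}.
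  \item[(L2)]
    If $v\ge0$ satisfies $-\dv(A\grad v)\le C(1+v)$ in a disc $B_{2r}$, then
    $\sup_{B_r}v\le C'(r^{-1}\|v\|_{L^2(B_{2r})}+r^2)$~\cite[Theorem 8.17]{GilbargTrudinger01}.
  \item[(L3)]
    Let $\mathcal A$ be a measurable symmetric matrix field on $\D$, with $\det\mathcal A=1$ and $\kappa^{-1}\le\mathcal A\le\kappa$.
    There is a $\kappa$-quasiconformal homeomorphism $\Phi\colon\D\to\D$ with $\Phi(0)=0$, such that $f\circ\Phi^{-1}$ is harmonic for every solution of $\dv(\mathcal A\grad f)=0$.
    For fixed $\kappa$, any sequence of such maps has a subsequence that converges uniformly, together with the inverses, to a homeomorphism of $\D$.
    These are the measurable Riemann mapping theorem and Mori's theorem (see~\cite[Chapters 3, 5 and 16]{AstalaIwaniecMartin09}).
\end{enumerate}

From now on, the zero set of a Bloch wave is regarded as a subset of $S$.

\subsection{Proof of the Nodal Domain Theorem (Theorem~\ref{t:nodal}).}\label{s:nodalMain}

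The first lemma says that a region close to the zero set has a large principal eigenvalue.

\begin{lemma}[Poincar\'e inequality near the zero set]\label{l:poincare}
  There exist $C,\delta_0>0$ with the following property.
  Let $Z$ be the zero set of a real Bloch wave, let $\delta\le\delta_0$, and let $O\subseteq S\setminus Z$ be an open set all of whose points are within distance $\delta$ of $Z$.
  Then
  \begin{equation*}
    \|v\|_{L^2}\le C\delta\,\|\grad v\|_{L^2}\qquad\text{for all }v\in W^{1,2}_0(O)\,.
  \end{equation*}
\end{lemma}

The second lemma removes the potential near the zero set.
It is important that the new coefficients are defined on $S$, and not only on $\tilde S$.

\begin{lemma}[Dividing by a positive solution]\label{l:divide}
  There exist $\kappa,\delta_1>0$ with the following property.
  Let $u$ be a real Bloch wave with zero set $Z$.
  Let $O\subseteq S$ be an open set all of whose points are within distance $\delta_1$ of $Z$, and let $\tilde O$ be its preimage in $\tilde S$.
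  Then there are a measurable symmetric matrix field $\mathcal A$ on $S$, with $\det\mathcal A=1$ and $\kappa^{-1}\le\mathcal A\le\kappa$, and a continuous real function $f$ on $\tilde O$, such that
  \begin{equation*}
    \dv(\mathcal A\grad f)=0\qquad\text{and}\qquad\tfrac23|u|\le|f|\le2|u|\qquad\text{in }\tilde O\,.
  \end{equation*}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:nodal}, part (1)]
  We prove the stronger statement that the zero set is $\delta$-dense in $S$ once $|\tau|$ is large.
  Suppose not.
  Then there are real Bloch waves $u_n$ with exponents $\tau_n$, such that $t_n=|\tau_n|\to\infty$ and the zero sets $Z_n$ converge in the Hausdorff metric to a closed set $Z\ne S$.
  (If infinitely many $Z_n$ are empty, we keep only these and take $Z=\emptyset$.)
  Let $O$ be the open $\delta_1/2$-neighbourhood of $Z$.
  For large $n$, Lemma~\ref{l:divide} applies to $u_n$ and $O$, and gives $\mathcal A_n$ and $f_n$.
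  We pass to subsequences freely below.

  \emph{Step 1: A harmonic function with the same growth.}
  Put $\theta_n=\tau_n/t_n$.
  By the Lax--Milgram theorem, there is a function $q_n\in W^{1,2}(S)$ of mean zero such that
  \begin{equation*}
    h_n=\theta_n(X)+q_n\qquad\text{solves}\qquad\dv(\mathcal A_n\grad h_n)=0\quad\text{on }\tilde S\,.
  \end{equation*}
  The $q_n$ are bounded in $W^{1,2}(S)$.
  By (L1) we may assume that $\theta_n\to\theta$, and that $h_n\to h$ uniformly.
  We have $h(gx)=h(x)+\theta(g)$ and $|\theta|=1$, so $h$ is not constant.

  In any coordinate disc, let $\Phi_n$ be the map that (L3) associates with $\mathcal A_n$, and let $\Phi$ be a subsequential limit.
  Then $h\circ\Phi^{-1}$ is a locally uniform limit of harmonic functions, and so is harmonic.
  In particular, if $h$ is constant on an open subset of a coordinate disc, it is constant on that disc.
  Since $\tilde S$ is connected, $h$ is not constant on any open set.
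  By the maximum principle, \emph{$h$ has no local minimum}.

  \emph{Step 2: The set of maximal growth.}
  The function $m_n=|u_n|e^{-t_nh_n}$ is invariant under deck transformations, so it is defined on $S$.
  Multiply $u_n$ and $f_n$ by a constant so that $\max_Sm_n=1$.
  By a diagonal argument, we may assume that
  \begin{equation*}
    m(U)=\lim_{n\to\infty}\frac1{t_n}\log\sup_Um_n\ \in[-\infty,0]
  \end{equation*}
  exists for each $U$ in a countable base of the topology of $S$.
  Let $T$ be the complement of the union of those $U$ for which $m(U)<0$.
  Then $T$ is closed, and it is not empty because $S$ is compact.
  A point lies outside $T$ exactly when $m_n\le e^{-\eta t_n}$ on one of its neighbourhoods, for some $\eta>0$ and all large $n$.
  The set $T$ does not change when we pass to further subsequences.
  We will show that $T\subseteq Z$ and that $T$ is open.
  Since $S$ is connected and $Z\ne S$, this is a contradiction.

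  \emph{Step 3: $T\subseteq Z$.}
  Let $x\notin Z$, and lift a small disc $B$ around $x$ to $\tilde S$.
  For large $n$, the function $u_n$ has no zero in a fixed neighbourhood of $\bar B$.
  By Step 1 there is a point $x'\in B$ with $h(x')<h(x)$.
  Harnack's inequality gives
  \begin{equation*}
    m_n(y)\le C\,|u_n(x')|\,e^{-t_nh_n(y)}\le C\,e^{-t_n(h_n(y)-h_n(x'))}\qquad\text{for all }y\in B\,.
  \end{equation*}
  The right hand side is exponentially small for $y$ near $x$, so $x\notin T$.

  \emph{Step 4: $T$ is open.}
  Let $x\in T$.
  By Step 3 we have $x\in O$.
  Choose a coordinate disc in $O$ centred at $x$, lift it to $\tilde S$, and rescale it to $\D$.
  Let $\Phi_n\to\Phi$ be as in Step 1, and put
  \begin{equation*}
    F_n=f_n\circ\Phi_n^{-1}\,,\qquad H_n=h_n\circ\Phi_n^{-1}\,,\qquad H=h\circ\Phi^{-1}\,.
  \end{equation*}
  All of these are harmonic in $\D$.
  Moreover $H_n\to H$ locally uniformly, and $|F_n|\le2e^{t_nH_n}$.
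  Since $|\grad F_n|$ is the modulus of a holomorphic function,
  \begin{equation*}
    s_n=\frac1{t_n}\log|\grad F_n|-H_n
  \end{equation*}
  is subharmonic, or identically $-\infty$.
  The gradient estimate for harmonic functions on discs of radius $1/t_n$ shows that, for any $\eta\ge0$,
  \begin{equation}\label{e:gradient}
    |F_n|\le2e^{t_n(H_n-\eta)}\text{ on an open set}
    \quad\Longrightarrow\quad
    s_n\le-\eta+o(1)\,,
  \end{equation}
  uniformly on compact subsets of that open set.
  In particular $s_n\le o(1)$ on $\{|z|\le3/4\}$.

  We claim that $T$ contains every point $y$ with $|\Phi(y)|<1/2$.
  Suppose that such a point lies outside $T$.
  Then~\eqref{e:gradient} applies near $\Phi(y)$ with some $\eta>0$, so $s_n\le-\eta/2$ on a fixed closed disc in $\{|z|<1/2\}$ for large $n$.
  Comparing $s_n$ with the harmonic measure of this disc in $\{|z|<3/4\}$, we find $\eta'>0$ such that
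  \begin{equation*}
    s_n\le-4\eta'\qquad\text{on }\{|z|\le1/2\}\,,\text{ for all large }n\,.
  \end{equation*}
  Let $B\subseteq\{|z|<1/2\}$ be a disc centred at $0$ on which $H<H(0)+\eta'$.
  By Step 1 there is a point $z'\in B$ with $H(z')<H(0)$.
  For $z\in B$ and large $n$, we have
  \begin{equation*}
    |F_n(z)|\le|F_n(z')|+\sup_B|\grad F_n|\le2e^{t_nH_n(z')}+e^{t_n(H(0)-2\eta')}\,.
  \end{equation*}
  Both terms are exponentially smaller than $e^{t_nH(0)}$.
  Hence $|F_n|e^{-t_nH_n}$ is exponentially small on a fixed neighbourhood of $0$, and so $m_n$ is exponentially small on a fixed neighbourhood of $x$.
  This contradicts $x\in T$.
  The claim follows, and so $T$ is open.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nodal}, part (2)]
  Fix $\delta'\le\min\{\delta_0,\delta_1\}$, to be chosen below.
  By the previous proof, we can take $R$ so large that the zero set $Z$ of $u$ is $\delta'$-dense in $S$.
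  Lemma~\ref{l:divide} then applies with $O=S$.
  By (L3), $Z$ is locally the zero set of a harmonic function, up to a homeomorphism.
  Hence $S$ is covered by finitely many open sets $O_j$, each compactly contained in a coordinate disc, such that $O_j\setminus Z$ has finitely many components.

  Let $D$ be a component of $S\setminus Z$.
  Along a lift of a loop $\gamma\subseteq D$ the function $u$ does not change sign, so $\chi(\gamma)=e^{\tau(\gamma)}$.
  Suppose that $\tau(\gamma)=0$ for all such loops.
  Then $u$ has a single valued branch $v$ on $D$.
  On each of the finitely many components of $O_j\cap D$, the function $v$ is a constant multiple of one fixed branch of $u$ on $O_j$.
  It follows that $v\in W^{1,2}(D)$, and that $v$ tends to zero at $\partial D$.
  Thus $v\in W^{1,2}_0(D)$, and we may use it as a test function in~\eqref{e:main}.
  Together with Lemma~\ref{l:poincare}, this gives
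  \begin{equation*}
    \Lambda^{-1}\int_D|\grad v|^2\le\|Q\|_{L^\infty}\int_Dv^2\le C\delta'^2\int_D|\grad v|^2\,.
  \end{equation*}
  For small $\delta'$ this forces $v=0$, which is absurd.

  Therefore every component of $S\setminus Z$ contains a loop on which $\tau\ne0$.
  Given a nodal domain in $M$, apply this to a component that contains one of its points.
  The folding map sends the resulting loop into the given nodal domain, and does not change the value of $\tau$ on it.
\end{proof}

\subsection{The Poincar\'e Inequality (Proof of Lemma~\ref{l:poincare}).}\label{s:poincare}

\begin{proof}[Proof of Lemma~\ref{l:poincare}]
  There exists $r_0>0$ such that the form $\int A\grad v\cdot\grad v+Qv^2$ is coercive on $W^{1,2}_0(B)$ for every coordinate disc $B$ of radius at most $r_0$.
  Suppose that a real solution $u$ is positive on the boundary of such a disc.
  Testing~\eqref{e:main} with the negative part of $u$ gives $u\ge0$ in $B$, and Harnack's inequality then gives $u>0$ in $B$.
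  The same applies to $-u$.
  Hence every coordinate circle of radius $r\le r_0$ that is centred at a point of $Z$ meets $Z$.

  By density, we may assume that $v$ is Lipschitz and compactly supported in $O$.
  It then vanishes somewhere on each of these circles, so its squared integral over the circle is at most $(2\pi r)^2$ times that of its gradient.
  Integrating over the radius gives
  \begin{equation}\label{e:localPoincare}
    \int_Bv^2\le Cr^2\int_B|\grad v|^2
  \end{equation}
  for each coordinate disc $B$ of radius $r\le r_0$ centred on $Z$.
  Now take a maximal $\delta$-separated subset of $Z$.
  The balls of radius $2\delta$ around its points cover $O$.
  If $\delta_0$ is small, each of them lies in a coordinate disc with the same centre and radius $C\delta\le r_0$, and these discs have bounded overlap.
  Summing~\eqref{e:localPoincare} over them proves the lemma.
\end{proof}

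\subsection{Dividing by a Positive Solution (Proof of Lemma~\ref{l:divide}).}\label{s:divide}

\begin{proof}[Proof of Lemma~\ref{l:divide}]
  The construction of $\phi$ below follows~\cite{LogunovEA20}.
  If $\delta_1$ is small, Lemma~\ref{l:poincare} and the Lax--Milgram theorem give $\psi\in W^{1,2}_0(O\setminus Z)$ such that $\phi=1+\psi$ solves~\eqref{e:main} in $O\setminus Z$.
  We extend $\psi$ to $S$ by zero.
  Testing the equation with $\psi$ gives $\|\grad\psi\|_{L^2}^2\le C\|\psi\|_{L^2}$.
  By Lemma~\ref{l:poincare} again, $\|\psi\|_{L^2}\le C\delta_1^2$.

  Next, test the equation with $\zeta\max\{-1,\min\{1,\psi/\epsilon\}\}$, where $\zeta\ge0$ is Lipschitz on $S$.
  Dropping a non-negative term and sending $\epsilon\to0$, we obtain
  \begin{equation*}
    -\dv(A\grad|\psi|)\le\|Q\|_{L^\infty}(1+|\psi|)\qquad\text{on }S\,.
  \end{equation*}
  Now (L2), with $r=\delta_1$, gives $|\psi|\le C\delta_1$.
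  We fix $\delta_1$ so that $1/2\le\phi\le3/2$.

  Lift $\phi$ to $\tilde S$, and put $f=u/\phi$.
  Let $\zeta$ be a Lipschitz function supported in a small disc in $\tilde O$.
  Since $u$ is continuous and vanishes on $Z$, the product $u\zeta$ is an admissible test function for the equation of $\phi$.
  The product $\phi\zeta$ is an admissible test function for the equation of $u$.
  By the symmetry of $A$,
  \begin{align*}
    \int\phi^2A\grad f\cdot\grad\zeta
      &=\int A\grad u\cdot\grad(\phi\zeta)-\int A\grad\phi\cdot\grad(u\zeta)\\
      &=-\int Qu\phi\zeta+\int Q\phi u\zeta=0\,.
  \end{align*}
  Thus $\dv(\phi^2A\grad f)=0$ throughout $\tilde O$, including across the zero set.
  By (L1), $f$ has a continuous representative there.
  The bounds $\frac23|u|\le|f|\le2|u|$ hold almost everywhere, and hence everywhere in $\tilde O$.

  It remains to replace $\phi^2A$ by a matrix of determinant one.
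  At a point of $\tilde O$ where $\grad f\ne0$, choose an orthonormal basis whose first vector is $\grad f/|\grad f|$.
  In this basis, write $\phi^2A\grad f=|\grad f|\,(j_1,j_2)$ and define
  \begin{equation*}
    \mathcal A=\begin{pmatrix}j_1&j_2\\ j_2&(1+j_2^2)/j_1\end{pmatrix}\,.
  \end{equation*}
  This does not depend on the choice of the second basis vector.
  At all other points, let $\mathcal A$ be the identity.
  Then $\mathcal A$ is symmetric, $\det\mathcal A=1$, and $\mathcal A\grad f=\phi^2A\grad f$ almost everywhere in $\tilde O$.
  By~\eqref{e:bounds} we have $j_1\ge1/(4\Lambda)$ and $|j|\le9\Lambda/4$, so $\kappa^{-1}\le\mathcal A\le\kappa$ with $\kappa$ depending only on $\Lambda$.
  Finally, a deck transformation multiplies $f$ by a non-zero real constant, and this does not change $\mathcal A$.
  Hence $\mathcal A$ descends to $S$.
\end{proof}

\end{document}
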